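\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ad}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{The Widest Complete Band Gaps of \\ Three-Dimensional Photonic Crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complete photonic band gap is an interval $(\alpha,\beta)$ of squared frequencies at which no electromagnetic wave propagates. We consider the problem of maximizing $\beta/\alpha$ over all three-dimensional non-magnetic media whose permittivity lies between $1$ and $\chi$. We prove that, up to logarithmic factors, the optimal value grows like $\chi^{5/9}$. The upper bound holds for every gap of every medium, including anisotropic and non-periodic ones. It is proved by cutting the flow lines of a low-frequency current into arcs. The lower bound is attained between the second and third bands of a two-phase isotropic crystal, a cubic network of coils wound from cables of shuffled strands. In particular, at high contrast a complete three-dimensional gap can be wider, by a power of $\chi$, than the one-dimensional gap of the quarter-wave stack.
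\end{abstract}

\maketitle

\section{Introduction}
A suitably patterned dielectric can forbid the propagation of light, in every direction and for every polarization, throughout an interval of frequencies. A central design problem is to make this interval as wide as the available materials allow. For the full Maxwell equations in three dimensions, what is known about the optimum comes mostly from computation. In this paper, we determine the power law that it obeys at high contrast.

We consider the Maxwell operator
\[
M_\eps = \curl \eps^{-1} \curl ,
\]
which acts on the divergence-free fields in $L^2(\R^3;\mathbb C^3)$ and is defined by its quadratic form. The permeability is one, and the spectral parameter is the squared frequency. For a \emph{contrast} $\chi>1$, the \emph{admissible set} of permittivities is
\[
\ad(\chi) := \{ \eps \in L^\infty(\R^3;\R^{3\times 3}) \colon \eps = \eps^t \ \textrm{ and } \ I \preceq \eps \preceq \chi I \ \textrm{ almost everywhere} \}.
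\]
No periodicity or regularity is assumed. A \emph{gap} of $\eps$ is an interval $(\alpha,\beta)$, with $0<\alpha<\beta<\infty$, that does not meet the spectrum $\sigma(M_\eps)$. We study
\[
\mathcal R^\star(\chi) := \sup \{ \beta/\alpha \colon (\alpha,\beta) \textrm{ is a gap of some } \eps \in \ad(\chi) \}.
\]
This is equivalent to maximizing the \emph{gap-to-midgap ratio} $G = 2(\beta-\alpha)/(\beta+\alpha)$.

\begin{thm} \label{thm:main}
There are absolute constants $c,C,\chi_0>0$ such that the following hold for $\chi\geq \chi_0$.
\begin{enumerate}
\item[(i)] There is a scalar permittivity with values in $\{1,\chi\}$, periodic with respect to a cubic lattice, which has a gap between its second and third bands with
\[ \beta/\alpha \geq c\, \chi^{5/9} (\log \chi)^{-2}. \]
\item[(ii)] Every gap of every $\eps\in\ad(\chi)$ satisfies
\[ \beta/\alpha \leq C\, \chi^{5/9} (\log \chi)^{4}. \]
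\end{enumerate}
Thus $\mathcal R^\star(\chi) = \chi^{5/9+o(1)}$, and the optimal gap-to-midgap ratio is $2-\chi^{-5/9+o(1)}$.
\end{thm}

The usual benchmark is the quarter-wave stack, which maximizes the first gap in one dimension \cite{Osting}. At normal incidence, its ratio is
\[
\frac{\beta}{\alpha} = \left( \frac{\pi}{2\arctan \chi^{-1/4}} - 1\right)^2 \sim \frac{\pi^2}{4}\, \chi^{1/2}.
\]
Since $5/9>1/2$, the crystal in (i) eventually has a wider gap in all directions than the stack has in one. By (ii), the exponent cannot be raised by using higher bands, anisotropic materials, quasicrystals, or disorder.

\subsection*{Overview}
The following heuristic explains the exponent; it is not used in the proofs. Divide $\eps$ by $\chi$ and put $\ell=\sqrt\chi$. If $\eps$ is viewed as a conductivity, a squared frequency is the resistance of a closed current divided by its inductance. Choose the unit of length so that $\beta\approx 1$. The wavelength in the background is then about $\ell$.

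A conductor much thicker than one carries eddy currents that would fill the gap, so we use wires of unit thickness. To make $\alpha$ small, many wires must be forced to carry the same current. There are two ways to do this. First, $\rho^2$ wires can be connected in parallel to form a cable of radius $\rho$. If they are repeatedly shuffled, unequal currents produce little magnetic field, provided $\rho^3\lesssim \ell$. Second, the cable can be wound into a solid coil of radius $R$. All turns carry the same current, provided the length $R^3/\rho^2$ of the cable is at most about $\ell$. The coil has $\alpha\approx R^{-2}$, and the two constraints allow $R^2\approx \ell^{10/9}=\chi^{5/9}$.

For the upper bound, we combine the modes below the gap into one current and cut its flow lines into long arcs. The gap implies that line integrals of a field over these arcs are nearly determined by a small number of parameters (Lemma \ref{lem:rank}). On the other hand, a field supported in a small cube is seen by few arcs. We show that these two facts are incompatible unless $R^9\lesssim \ell^5$, up to logarithms.

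\subsection*{Related work}
Our starting point is the paper of Kao and Osting \cite{KO}, who maximize the gap-to-midgap ratio of periodic Schr\"odinger operators under pointwise bounds on the potential. In the plane, under geometric assumptions, they show that $\beta/\alpha$ has a finite high-contrast limit given by disks. Their limiting problem for higher gaps is the Payne--P\'olya--Weinberger problem, whose planar case was recently solved in \cite{HSZZ}. We ask their high-contrast question for the Maxwell operator, where the answer is of a different kind.

Complete gaps were first computed for the diamond structure \cite{HCS}. Numerical optimization has since been carried out in two dimensions \cite{CD,SH} and in three \cite{Men}. Klatt, Steinhardt, and Torquato \cite{KST} observed numerically that the gaps of optimized crystal networks depend on the contrast much as that of the quarter-wave stack does. Theorem \ref{thm:main} shows that the true optimum does not follow this law asymptotically.

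Rigorous results on the existence of gaps and on high-contrast spectra include \cite{FK} for scalar models and \cite{Filonov,CC,LVJA} for the three-dimensional Maxwell operator. These works treat particular families of media. Upper bounds over all structures were sought by Rechtsman and Torquato \cite{RT}, whose bounds are sharp at low contrast. For periodic media, comparison with a homogeneous medium gives $\beta/\alpha\leq\chi$; see, {\it e.g.}, \cite{Itin}. We know of no earlier three-dimensional upper bound of smaller order than $\chi$, and of no earlier example that exceeds the order $\chi^{1/2}$.

Several ideas come from elsewhere. Shuffling insulated strands to suppress eddy currents is the principle of Litz wire. That a connected wire network reflects long waves is familiar from \cite{Pendry}. The routing in Appendix \ref{sec:routing} is of the type introduced by Kolmogorov and Barzdin \cite{KB}. Our use of flow lines is a smooth version of Smirnov's decomposition of solenoidal fields \cite{Smirnov}, and Lemma \ref{lem:weight} is a continuous version of the leverage score reweighting in \cite{Cohen}.

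\subsection*{Outline}
In Section \ref{sec:torus}, we reduce both parts of Theorem \ref{thm:main} to eigenvalue problems on large tori. Part (i) is proved in Section \ref{sec:lower} and part (ii) in Section \ref{sec:upper}. Section \ref{sec:disc} contains a discussion.

\section{The eigenvalue problem on a torus} \label{sec:torus}
We write $X\lesssim Y$ if $X\leq CY$ with an absolute constant $C$, and $X\asymp Y$ if also $Y\lesssim X$. Unmarked norms of functions are $L^2$ norms. Multiplying $\eps$ by a constant, or dilating it, multiplies the spectrum by a constant. From now on, we therefore assume that
\[
\ell^{-2} I \preceq \eps \preceq I, \qquad \ell := \sqrt\chi, \qquad \kappa := \log \ell \geq 1.
\]

Let $\eps$ be given on the torus $\T=\R^3/D\Z^3$. For $a\in H(\curl;\T)$, define
\[
\|a\|_\eps^2 = \int_\T \eps a\cdot \overline a \ dx
\qquad \textrm{and} \qquad
[a] = \min_{\phi\in H^1(\T)} \|a-\nabla\phi\|_\eps .
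\]
Both $[a]$ and $\|\curl a\|$ depend only on the class of $a$ modulo gradients. The divergence-free representative of a class lies in $H^1$ and satisfies
\[
\|\nabla a\| = \|\curl a\| \qquad \textrm{and} \qquad \ell^{-1}\|a\| \leq [a] \leq \|a\|.
\]
The Rayleigh quotient $\|\curl a\|^2/[a]^2$ thus has discrete min-max eigenvalues
\[ 0=\lambda_1=\lambda_2=\lambda_3<\lambda_4\leq\cdots . \]
The representative $E$ of an eigenclass with $\|E\|_\eps=[E]$ solves $\curl\curl E=\lambda\eps E$. Through $H=\curl E$, the positive $\lambda_j$ are exactly the positive eigenvalues of $M_\eps$ on $\T$. Fields are taken to be real, except in the proof of Lemma \ref{lem:torus}. Let $N(\lambda)=\#\{j\colon \lambda_j\leq\lambda\}$. Testing with Fourier modes gives
\begin{equation} \label{e:weyl}
N(\lambda) \gtrsim \big( D\sqrt\lambda/\ell \big)^3 .
\end{equation}

\begin{lem} \label{lem:torus} Let $0<\alpha<\beta$.
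\begin{enumerate}
\item[(a)] Let $\eps$ be $P\Z^3$-periodic. If $(\alpha,\beta)$ contains no $\lambda_j$ whenever $D$ is a large multiple of $P$, then $(\alpha,\beta)$ is a gap of $\eps$.
\item[(b)] Let $(\alpha/4,4\beta)$ be a gap of an arbitrary $\eps$. Restrict $\eps$ to $[0,D)^3$ and regard it as a function on $\T$. Then $N(\beta)-N(\alpha)=O(D^2)$ as $D\to\infty$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) By Floquet--Bloch theory \cite{Kuchment}, the Bloch eigenvalues at rational quasi-momenta are dense in $\sigma(M_\eps)$. The corresponding eigenfields are periodic on large tori.

(b) The operator $\mathcal M(E,H)=(i\eps^{-1}\curl H,-i\curl E)$ on $\R^3$ is self-adjoint for the norm $(\|E\|_\eps^2+\|H\|^2)^{1/2}$. Its nonzero spectrum consists of the square roots of the nonzero points of $\sigma(M_\eps)$. The $\nu=N(\beta)-N(\alpha)$ eigenvalues $\omega_j^2\in(\alpha,\beta]$ on $\T$ give solutions $U_j=(E_j,H_j)$ of $\mathcal MU_j=\omega_jU_j$ in the cube. We may take the $H_j$ orthonormal, so that $\|U_j\|^2=2$ and $\|\nabla H_j\|^2=\|\curl H_j\|^2\leq\beta$.

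Let $\zeta(x)=\min\{1,\dist(x,\R^3\setminus[0,D]^3)/\delta\}$ with $\delta=4\ell/\sqrt\alpha$. Since $\dist(\omega_j,\sigma(\mathcal M))\geq\sqrt\alpha/2$,
\[
\tfrac12\sqrt\alpha\, \|\zeta U_j\| \leq \|(\mathcal M-\omega_j)\zeta U_j\| \leq (\ell/\delta)\|U_j\| .
\]
Hence $\|\zeta H_j\|^2\leq 1/2$, and half of the mass of $H_j$ lies within distance $\delta$ of the boundary. Cover this layer by $O(D^2)$ disjoint subcubes $Q$ of side $s$, where $s^2\beta\leq1/4$. The Poincar\'e inequality gives $\int_Q|H_j|^2\leq |Q|^{-1}|\int_QH_j|^2+s^2\int_Q|\nabla H_j|^2$. Summing over $Q$ and $j$ and using Bessel's inequality, we obtain $\nu/2\leq O(D^2)+\nu/4$.
\end{proof}

\section{A crystal with a wide gap} \label{sec:lower}
Let $t$ be the integer with $t^{18}\leq\chi<(t+1)^{18}$. We assume that $t$ is large, and set
\[
n=t^6, \qquad \rho=100\,t^3, \qquad q=24\,t^2, \qquad P=q\rho\asymp t^5 .
\]
We use three nested lattices, viewed as nearest-neighbor graphs. Points of $\Z^3$ are \emph{sites}, points $c\in\rho\Z^3$ are the centers of \emph{blocks} $c+[-\rho/2,\rho/2]^3$, and points of $P\Z^3$ are \emph{nodes}.

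For $s\in\{1,\rho,P\}$, the \emph{sleeve} of a subgraph of $s\Z^3$ is the set of points within $\ell^\infty$-distance $s/4$ of its edges. Let $\theta\colon\R\to[0,1]$ equal $1$ on $[-\frac14,\frac14]$, vanish outside $(-\frac34,\frac34)$, and be linear in between. The functions $\theta^s_y(x)=\prod_i\theta((x_i-y_i)/s)$, $y\in s\Z^3$, form a partition of unity with the following property:
\begin{equation} \label{e:sleeve}
\textrm{on the sleeve of an edge $yy'$ of $s\Z^3$, only $\theta^s_y$ and $\theta^s_{y'}$ can be nonzero.}
\end{equation}

\subsection{Coils}
We replace each edge $e$ of $P\Z^3$ by a self-avoiding path $c_0,\ldots,c_K$ in $\rho\Z^3$ with the same endpoints, called its \emph{coil}. We describe the coil from $0$ to $Pe_1$, in units of $\rho$. The others are obtained by translation and cyclic permutation of the coordinates.

The path follows the axis to $x_1=q/3$. For $j=q/3,\,q/3+2,\ldots,2q/3-2$, it then does the following. In the plane $x_1=j$, it spirals counterclockwise out from the axis until it has filled the square $|x_2|,|x_3|\leq q/8$. It steps to the plane $x_1=j+1$, returns to the axis along two segments, and steps to $x_1=j+2$. Finally, it follows the axis from $x_1=2q/3$ to $x_1=q$. Thus $K\asymp q^3\asymp t^6$, the coordinate $x_1$ is monotone along the coil, and different coils meet only at nodes.

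Let $a^e(x)=\zeta(x/P)\, e_1\times x/P$. Here $\zeta$ is a fixed smooth cutoff which equals one on $[\frac13,\frac23]\times[-\frac18,\frac18]^2$ and is supported in $[\frac{3}{10},\frac{7}{10}]\times[-\frac16,\frac16]^2$. Each spiral contributes $\asymp \rho q^2$ to the line integral of $a^e$, and each return contributes $O(\rho q)$. Therefore
\begin{equation} \label{e:ae}
|\nabla a^e|\lesssim 1/P \qquad \textrm{and} \qquad \int_{\textrm{coil of } e} a^e\cdot dl \asymp \rho q^3\asymp t^9 .
\end{equation}
The fields $a^e$ have disjoint supports, and each support is at distance $\gtrsim P$ from all other coils.

\subsection{Strands}
Let $B_0,\ldots,B_K$ be the blocks of a coil from the node $v$ to the node $v'$. For $1\leq k\leq K$, let $o_k$ be the center of the face $B_{k-1}\cap B_k$. The $n$ sites of this face whose tangential coordinates relative to $o_k$ are $(2i,2j)$, $0\leq i,j<t^3$, are its \emph{terminals}. A \emph{labeling} of the face is an enumeration $y_{k,1},\ldots,y_{k,n}$ of its terminals. We also put $o_0=y_{0,s}=v$ and $o_{K+1}=y_{K+1,s}=v'$.

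Given the labelings, Appendix \ref{sec:routing} provides paths $\gamma_{k,s}$ in $\Z^3\cap B_k$ from $y_{k,s}$ to $y_{k+1,s}$ with these properties.
\begin{enumerate}
\item[(R1)] Each $\gamma_{k,s}$ consists of a bounded number of segments, lies in the sleeve of the coil, and meets $\partial B_k$ only at terminals that are its endpoints.
\item[(R2)] For $0<k<K$, the $n$ paths in $B_k$ are vertex-disjoint. As a set of paths, they depend only on the bijection $y_{k,s}\mapsto y_{k+1,s}$.
\item[(R3)] In the block of a node, the paths of all six coils lie in one tree, which does not depend on the labelings.
\end{enumerate}
The concatenation of $\gamma_{0,s},\ldots,\gamma_{K,s}$ is a \emph{strand}, and the $n$ strands form the \emph{cable} of $e$. A strand has length $\asymp K\rho\asymp t^9$, and so does its part outside the two node blocks. The cable lies in the sleeve of $e$.

Fix an even mollifier $\eta$ supported in the ball of radius $1/4$, and write $\tilde a=\eta*a$. Let $a_B$ be the mean of $a$ over the doubled block $2B$. For a polygon $\gamma\subset B$ with a bounded number of sides, we have
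\begin{equation} \label{e:line}
\Big| \int_\gamma (\tilde a-a_B)\cdot dl \Big|^2 \lesssim \rho\kappa\, \|\nabla a\|^2_{L^2(2B)} .
\end{equation}
Indeed, by the Poincar\'e inequality, a cutoff of $a-a_B$ has Dirichlet integral $\lesssim\|\nabla a\|^2_{L^2(2B)}$ on $\R^3$. The mollified length measure of a side has Newtonian energy $\lesssim\int_0^{2\rho}\!\int_0^{2\rho}(1+|r-r'|)^{-1}dr\,dr'\lesssim\rho\kappa$, and \eqref{e:line} follows by duality.

Let $b_{k,s}(a)$ be the line integral of $\tilde a$ along the segment from $o_k$ to $y_{k,s}$, then along $\gamma_{k,s}$, and then along the segment from $y_{k+1,s}$ to $o_{k+1}$. The sum $\sum_k b_{k,s}(a)$ is the integral of $\tilde a$ over strand $s$. Define
\[
\bar b_k=\frac1n\sum_{s} b_{k,s}, \qquad
b_k^0=(b_{k,s}-\bar b_k)_{s=1}^n\in\R^n, \qquad
S_k=\sum_{j<k}b_j^0, \qquad
I_e=\sum_{k=0}^K\bar b_k .
\]
The next lemma says that, for good labelings, all strands see nearly the same integral.

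\begin{lem} \label{lem:litz}
The labelings can be chosen so that, for all $a\in H^1_{\rm loc}$ and all $k\leq K+1$,
\[
|S_k(a)|^2 \lesssim t^9\kappa^2 \sum_{j=0}^K\|\nabla a\|^2_{L^2(2B_j)} .
\]
\end{lem}
\begin{proof}
The map $b_j^0$ vanishes on constant fields. View it as an operator from $H^1(2B_j)$ modulo constants, with the norm $\|\nabla a\|$, to $\R^n$, and put $X_j=b^0_j(b_j^0)^*$. By \eqref{e:line}, $\tr X_j\lesssim n\rho\kappa$. The squared norm of $S_k$ on the direct sum of these spaces is $\|\sum_{j<k}X_j\|\leq\|\sum_{j=0}^KX_j\|$.

Choose the labelings independently and uniformly at random. By (R2) and (R3), the law of $X_j$ is invariant under conjugation by permutation matrices. Since $X_j$ annihilates constant vectors, $\|\mathbb EX_j\|=\mathbb E\tr X_j/(n-1)\lesssim\rho\kappa$. The matrices with even $j$ are independent, as are those with odd $j$. For independent positive semidefinite $n\times n$ matrices of norm at most $M$, the matrix Chernoff inequality \cite[Theorem 5.1.1]{Tropp} states that
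\[
\mathbb E\Big\|\sum X_j\Big\| \leq (e-1)\Big\|\sum\mathbb EX_j\Big\|+M\log n .
\]
Applied to each family, it gives $\mathbb E\|\sum_{j=0}^K X_j\|\lesssim K\rho\kappa+n\rho\kappa^2\lesssim t^9\kappa^2$.
\end{proof}

We fix such labelings, using the same ones for parallel cables. Let $\G\subset\Z^3$ be the graph formed by all strands, and define the $P\Z^3$-periodic permittivity
\[
\eps = \begin{cases} 1 & \textrm{on the sleeve of } \G \\ 1/\chi & \textrm{elsewhere.} \end{cases}
\]

\subsection{The two edges of the gap}
Let $D\geq10P$ be a multiple of $P$. Let $\mathcal Z$ be the space of divergence-free flows $f=(f_e)$ on the graph $P\Z^3/D\Z^3$. Its dimension is $d=2(D/P)^3+1$.

\begin{prop} \label{prop:low}
We have $\lambda_d\lesssim t^{-10}$.
\end{prop}
\begin{proof}
For $f\in\mathcal Z$, send the current $f_e/n$ along each strand of the cable of $e$, and mollify with $\eta$. The resulting field $J$ is divergence-free and supported where $\eps=1$, and $\int J\cdot a=\sum_ef_eI_e(a)$.

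Outside the node blocks, the cable of $e$ has $\lesssim nK\rho$ lattice edges, each with current $f_e/n$. Inside a node block, its currents are at most $|f_e|$ and their absolute values sum to $\lesssim\rho|f_e|$. Hence
\[
\|J\|^2\lesssim (K\rho/n+\rho)|f|^2\lesssim t^3|f|^2 .
\]
By \eqref{e:ae}, $b_{k,s}(a^e)$ differs by $O(\rho^2/P)$ from the integral of $a^e$ along the coil from $o_k$ to $o_{k+1}$. Since $K\rho^2/P\asymp t^7$, we get $I_e(a^e)\asymp t^9$. Also $I_{e'}(a^e)=0$ for $e'\neq e$. For $f\neq0$, the field $a=\sum_ef_ea^e$ therefore satisfies
\[
[a]^2\geq\frac{(\int J\cdot a)^2}{\|J\|^2}\gtrsim t^{15}|f|^2
\qquad \textrm{and} \qquad
\|\curl a\|^2\lesssim P|f|^2\lesssim t^5|f|^2 .
\]
The result follows from the min-max principle.
\end{proof}

\begin{prop} \label{prop:high}
We have $\lambda_{d+1}\gtrsim\kappa^{-2}$.
\end{prop}
\begin{proof}
Let $a$ be divergence-free, and impose the $d$ linear conditions $(I_e(a))_e\perp\mathcal Z$. It suffices to show that $[a]^2\lesssim\kappa^2\|\nabla a\|^2$. The conditions say that there are numbers $p_v$ with $I_e(a)=p_{v'}-p_v$ for each edge $e$ from $v$ to $v'$. For a function $\phi$ on sites and a lattice edge $xy$, put
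\[
r_\phi(xy)=\int_x^y\tilde a\cdot dl-\phi(y)+\phi(x).
\]
Let $a_v$ be the mean of $a$ over $v+[-2P,2P]^3$, and let $\E_v$ be the integral of $|\nabla a|^2$ over this cube. Then $\sum_v\E_v\lesssim\|\nabla a\|^2$.

\emph{Step 1: a potential on $\G$.} On strand $s$ of the cable from $v$ to $v'$, define
\begin{equation} \label{e:phi}
\phi(x)=p_v+\int_v^x\tilde a\cdot dl-\vartheta(x)\,(S_{K+1})_s .
\end{equation}
Here the integral follows the strand, and $\vartheta$ is $0$ in $B_0$, $1$ in $B_K$, and linear in arclength in between. The integral over the whole strand is $I_e+(S_{K+1})_s$, so in $B_K$ the formula reads $\phi(x)=p_{v'}+\int_{v'}^x\tilde a\cdot dl$. By (R2) and (R3), $\phi$ is well defined on $\G$. Formula \eqref{e:phi} keeps its form if the cable is traversed backward, and so does Lemma \ref{lem:litz}. Each cable contributes $\lesssim t^{-9}|S_{K+1}|^2$ to the sum of $r_\phi^2$, so
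\begin{equation} \label{e:onG}
\sum_{xy\in\G}r_\phi(xy)^2\lesssim\kappa^2\|\nabla a\|^2 .
\end{equation}

\emph{Step 2: extension near a node.} Fix $v$, and let $L_v(x)=p_v+a_v\cdot(x-v)$. For a function $u$ on the sites of $Q_v=v+[-P,P]^3$, write
\[
\|u\|_v^2=\sum_{xy}|u(x)-u(y)|^2+P^{-2}\sum_x u(x)^2 .
\]
We claim that there is a function $u_v$ which equals $\phi-L_v$ on the six cables at $v$ and satisfies
\begin{equation} \label{e:ext}
\|u_v\|_v^2\lesssim t^{18}\kappa^2\E_v .
\end{equation}
Orient these cables away from $v$. On each of them, put
\[
m_k=\sum_{j<k}\bar b_j(a-a_v)
\qquad \textrm{and} \qquad
\delta_k=\sqrt{\rho\kappa}\,\|\nabla a\|_{L^2(2B_k)}+\rho|a_{B_k}-a_v| .
\]
By \eqref{e:line}, $|m_{k+1}-m_k|\lesssim\delta_k$. Let $\Delta$ be the sum of $\delta_k^2$ over the six cables. The Poincar\'e inequality gives
\[
\Delta\lesssim(\rho\kappa+P^2/\rho)\,\E_v\lesssim t^7\E_v .
\]

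Identify the block centers in $Q_v$ with $\{-q,\ldots,q\}^3$. For $0\leq j\leq q$, let $U_i(\pm j)$ be the value of $m_k$ at the first block with $i$-th coordinate $\pm j$ on the coil in direction $\pm e_i$. In particular, $U_i(0)=0$. The blocks of this coil with a given $i$-th coordinate are consecutive, and there are $\lesssim q^2$ of them. By the Cauchy--Schwarz inequality,
\[
\sum_j|U_i(j+1)-U_i(j)|^2\lesssim q^2\Delta, \qquad
\max_jU_i(j)^2\lesssim q^3\Delta, \qquad
\sum_k|m_k-U_i(c_k\cdot e_i)|^2\lesssim q^4\Delta,
\]
where the last sum is over the coil in direction $\pm e_i$. Since the first third of each coil is straight, we also have $U_i(j)^2\lesssim q\Delta$ for $|j|\leq q/8$.

Let $g_0(c)=\sum_iU_i(c\cdot e_i)$. The transverse coordinates on a coil are at most $q/8$ in absolute value and $K\lesssim q^3$, so the preceding bounds give $\sum_k|m_k-g_0(c_k)|^2\lesssim q^4\Delta$. Define $g(c_k)=m_k$ on the six coils and $g=g_0$ elsewhere. Estimating $g_0$ and $g-g_0$ separately, we find
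\[
\sum_{cc'}|g(c)-g(c')|^2+q^{-2}\sum_cg(c)^2\lesssim q^4\Delta .
\]
The interpolant $w=\sum_cg(c)\theta^\rho_c$ therefore satisfies $\|w\|_v^2\lesssim\rho q^4\Delta\lesssim t^{18}\E_v$.

Now let $x\in\gamma_{k,s}\cap Q_v$. By (R1) and \eqref{e:sleeve}, $w(x)=m_k+O(\delta_{k-1}+\delta_k)$, where $\delta_{-1}=0$. By \eqref{e:phi} and \eqref{e:line},
\[
\phi(x)-L_v(x)=m_k+(S_k)_s-\vartheta(x)(S_{K+1})_s+O(\delta_k).
\]
Each $\gamma_{k,s}$ has $\lesssim\rho$ sites. The sum of $(\phi-L_v-w)^2$ over the six cables is thus at most a constant times
\[
\rho K\cdot t^9\kappa^2\E_v+\rho n\Delta\lesssim t^{18}\kappa^2\E_v .
\]
Taking $u_v=\phi-L_v$ on these cables and $u_v=w$ elsewhere proves \eqref{e:ext}.

\emph{Step 3: extension to all sites.} By \eqref{e:sleeve}, the function $\sum_v\theta^P_v\,(L_v+u_v)$ agrees with $\phi$ on $\G$. We denote it again by $\phi$. For adjacent nodes $v$ and $v'$,
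\[
|L_{v'}(v')-L_v(v')|^2=m_{K+1}^2\lesssim K\Delta\lesssim t^{13}\E_v
\qquad \textrm{and} \qquad
|a_v-a_{v'}|^2\lesssim(\E_v+\E_{v'})/P .
\]
Hence $\|L_{v'}-L_v\|_v^2\lesssim t^{18}(\E_v+\E_{v'})$, and the same bound holds on the neighboring cubes. On $Q_v$ we have
\[
\phi-L_v=\sum_{|v'-v|_\infty\leq P}\theta_{v'}^P\,(L_{v'}-L_v+u_{v'}) .
\]
Each $v'$ here is joined to $v$ by at most three edges, and $|\nabla\theta^P_{v'}|\lesssim1/P$. By the Poincar\'e inequality, the sum of $r_{L_v}^2$ over $Q_v$ is $\lesssim P^2\E_v$. Together with \eqref{e:ext}, these facts give
\begin{equation} \label{e:offG}
\sum_{\textrm{all } xy}r_\phi(xy)^2\lesssim t^{18}\kappa^2\|\nabla a\|^2 .
\end{equation}

\emph{Step 4: extension to the torus.} For a site $y$, let $l_y(x)=\phi(y)+\tilde a(y)\cdot(x-y)$, and put $\Phi=\sum_y\theta^1_yl_y$. Near a site $y_0$,
\[
a-\nabla\Phi=\sum_y\theta_y^1\,(a-\tilde a(y))-\sum_y(l_y-l_{y_0})\nabla\theta^1_y .
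\]
By the Poincar\'e inequality, the first sum has norm $\lesssim\|\nabla a\|$. For the same reason, within bounded distance of a lattice edge $yy'$ we have $|l_y-l_{y'}|\leq|r_\phi(yy')|+C\|\nabla a\|_{L^2(y+[-2,2]^3)}$. On the sleeve of an edge of $\G$, only the residual of that edge occurs, by \eqref{e:sleeve}. Since $\chi\geq t^{18}$, \eqref{e:onG} and \eqref{e:offG} yield
\[
[a]^2\leq\|a-\nabla\Phi\|_\eps^2\lesssim\|\nabla a\|^2+\sum_{xy\in\G}r_\phi(xy)^2+\frac1\chi\sum_{\textrm{all } xy}r_\phi(xy)^2\lesssim\kappa^2\|\nabla a\|^2 . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
The constants in Propositions \ref{prop:low} and \ref{prop:high} do not depend on $D$. By Lemma \ref{lem:torus}(a), an interval $(Ct^{-10},c\kappa^{-2})$ is a gap, and $t^{10}\asymp\chi^{5/9}$. The number of bands below it is $\lim_{D\to\infty}d/(D/P)^3=2$.
\end{proof}

\section{An upper bound for all media} \label{sec:upper}
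Let $(\alpha,\beta)$ be a gap of $\eps$. We may assume that $\beta>16\alpha$ and, after a dilation, that
\[
\beta=4 \qquad \textrm{and} \qquad \alpha=\tfrac14R^{-2}, \qquad \textrm{where } R>1 .
\]
Restrict $\eps$ to a torus $\T$ as in Lemma \ref{lem:torus}(b), and let $m=N(R^{-2})-3$. By that lemma and \eqref{e:weyl}, we can fix $D$, much larger than $\ell$, so that
\begin{equation} \label{e:count}
N(1)\leq2m \qquad \textrm{and} \qquad D^3\lesssim m\ell^3 .
\end{equation}
We will deduce from \eqref{e:count} alone that
\begin{equation} \label{e:goal}
R^9\lesssim\kappa^{17}\ell^5 .
\end{equation}
Dyadic cubes are those obtained by repeatedly bisecting $[0,D)^3$.

\subsection{A current and a test field}
We first extract a single length scale from the modes below the gap.

\begin{lem} \label{lem:field}
There are a dyadic length $\Lambda$ with $R\lesssim\Lambda\lesssim\ell$, a smooth divergence-free field $J$, and a $C^1$ field $A$ such that, with $V:=m\Lambda R^2$,
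\[
\int J\cdot A\gtrsim V/\kappa \qquad \textrm{and} \qquad \int|J|^2\leq\int\eps^{-1}J\cdot J\lesssim V .
\]
Moreover, the numbers $A_Q=\sup_{2Q}(|A|+\Lambda|\nabla A|)$, for dyadic cubes $Q$ of side $\Lambda$, satisfy $A_Q\leq1$ and $\sum_QA_Q^2\lesssim m$.
\end{lem}
\begin{proof}
Let $E_1,\ldots,E_m$ be eigenfields for the eigenvalues $\lambda_4,\ldots,\lambda_{m+3}$, with orthonormal curls. The currents $J_i=\curl\curl E_i=\lambda_{i+3}\eps E_i$ are divergence-free and have mean zero. They are orthonormal for $\|X\|_{-1}=\|(-\Delta)^{-1/2}X\|$ and orthogonal for $\int\eps^{-1}X\cdot X$, and
\[
\|J_i\|^2\leq\int\eps^{-1}J_i\cdot J_i=\lambda_{i+3}\leq R^{-2}.
\]

We use an orthonormal basis $\{\psi\}$ of the mean-zero vector fields made of periodized, compactly supported $C^2$ wavelets \cite{Meyer}. A bounded number of them belongs to each dyadic cube. If the cube of $\psi$ has side $\Lambda_\psi$, then $\psi$ is supported within distance $C\Lambda_\psi$ of it, and $|\psi|+\Lambda_\psi|\nabla\psi|\lesssim\Lambda_\psi^{-3/2}$. For mean-zero $X$, we have $\|X\|_{-1}^2\asymp\sum_\psi\Lambda_\psi^2\langle X,\psi\rangle^2$. By scaling, the constants do not depend on $D$.

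Let $p_\psi=\Lambda_\psi^2\sum_i\langle J_i,\psi\rangle^2$. Then $\sum_\psi p_\psi\asymp m$, and $p_\psi\leq\Lambda_\psi^2\|\curl\psi\|^2\lesssim1$ by Bessel's inequality. The scales $\Lambda_\psi<cR$ contribute at most $c^2R^2\sum_i\|J_i\|^2\leq c^2m$ to the sum. By \eqref{e:count}, the scales $\Lambda_\psi>C\ell$ contribute $\lesssim D^3/(C\ell)^3\lesssim m/C^3$. For suitable $c$ and $C$, one of the remaining $O(\kappa)$ scales, $\Lambda$, therefore contributes $\gtrsim m/\kappa$. From now on, $\psi$ ranges over this scale.

Let $X=\sum_i\pm J_i$ with independent uniform signs. Put $Y_\psi=\Lambda\langle X,\psi\rangle$, and let $y_\psi$ be $Y_\psi$ truncated to $[-1,1]$. Since $\mathbb EY_\psi^2=p_\psi\lesssim1$ and $\mathbb EY_\psi^4\leq3p_\psi^2$, the Paley--Zygmund inequality gives $\mathbb Ey_\psi^2\gtrsim p_\psi$. We can thus fix the signs so that
\[
m/\kappa\lesssim\sum_\psi y_\psi^2\leq\sum_\psi y_\psi Y_\psi\lesssim\|X\|_{-1}^2=m .
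\]
Take $A=c\Lambda^{3/2}\sum_\psi y_\psi\psi$ with $c$ small, and take for $J$ a fine mollification of $\Lambda^{1/2}R^2X$.
\end{proof}

\subsection{Cutting the flow lines into arcs}
Let $k=\lceil\log_2\ell\rceil\asymp\kappa$ and $L=C_0k\ell$. The absolute constant $C_0$ will be fixed in Lemma \ref{lem:rank}, and is large enough that $L\geq\Lambda$.

Follow the flow of $J$ from $x\in\T$ for a long time $t_*$. Let $t_j(x)$ be the first time at which the line integral of $A$ along the trajectory equals $jL$. Whenever $j\geq0$ and $t_{j+1}(x)\leq t_*$, the pair $z=(x,j)$ defines an \emph{arc} $\gamma_z$, the piece of trajectory between the times $t_j(x)$ and $t_{j+1}(x)$. We give the set $Z_0$ of these pairs the measure $\mu=t_*^{-1}dx\times(\textrm{counting measure})$. The arcs of one trajectory occupy disjoint time intervals, and the flow preserves volume. Hence
\begin{equation} \label{e:occup}
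\int_{Z_0}\int_{\gamma_z}f\,dt\,d\mu(z)\leq\int_\T f\,dx \qquad \textrm{for all Borel } f\geq0 .
\end{equation}
The number of arcs on a trajectory is at least $L^{-1}\int_0^{t_*}A\cdot J\,dt-1$. Thus, for large $t_*$,
\[
\mu(Z_0)\geq L^{-1}\int J\cdot A-D^3/t_*\gtrsim V/(\kappa L).
\]
By \eqref{e:occup} and Markov's inequality, there is a subset $Z\subset Z_0$ with
\begin{equation} \label{e:Z}
\mu(Z)\gtrsim\frac{V}{\kappa L} \qquad \textrm{and} \qquad \int_{\gamma_z}\eps^{-1}J\cdot J\,dt\lesssim\kappa L \quad \textrm{for } z\in Z .
\end{equation}

On an arc, let $\tau$ be the line integral of $A$ from the initial point. It starts at $0$ and ends at $L$, but need not be monotone. For a smooth function $h$ on $\R$ supported in $(0,L)$, define
\[
(T_ha)(z)=\int_{\gamma_z}h(\tau)\,a\cdot J\,dt, \qquad z\in Z .
\]
The Cauchy--Schwarz inequality on each arc, \eqref{e:Z}, and \eqref{e:occup} give
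\begin{equation} \label{e:Tbound}
\|T_ha\|_{L^2(Z)}\lesssim\sqrt{\kappa L}\,\|h\|_\infty\|a\|_\eps .
\end{equation}
Since $d\tau/dt=A\cdot J$, integration by parts along the arcs gives
\begin{equation} \label{e:parts}
T_h(\nabla\phi)=-T_{h'}(\phi A),
\end{equation}
first for smooth $\phi$ and then, by \eqref{e:Tbound}, for all $\phi\in H^1(\T)$.

We fix $h$ so that
\[
0\leq h\leq1, \qquad \int h\geq L/2, \qquad \|h^{(j)}\|_\infty\leq(C_1k/L)^j \quad \textrm{for } 0\leq j\leq k,
\]
with $C_1$ absolute. For example, convolve the indicator of $[L/4,3L/4]$ with $k$ mollifiers of radius $L/(8k)$. Note that $T_hA$ is the constant $\int h$.

The gap enters through the next lemma. We give $H(\curl;\T)$ the norm
\[ \|a\|_*^2=\|\curl a\|^2+\ell^{-2}\|a\|^2 . \]

\begin{lem} \label{lem:rank}
If $C_0$ is large enough, there is a subspace $W\subset L^2(Z)$ with $\dim W\lesssim\kappa m$ such that
\[
\dist(T_ha,W)\lesssim\kappa\sqrt\ell\,\|a\|_* \qquad \textrm{for all } a\in H(\curl;\T).
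\]
\end{lem}
\begin{proof}
Let $\phi_a$ be the mean-zero minimizer in the definition of $[a]$, and let $\mathcal Sa=\phi_aA$. This defines a bounded linear operator on $H(\curl;\T)$. If $a$ is $\eps$-orthogonal to the $N(1)\leq2m$ eigenfields with $\lambda_j\leq1$, then
\begin{equation} \label{e:high}
\|a-\nabla\phi_a\|_\eps\leq\|\curl a\|, \qquad \textrm{and so} \qquad \|\nabla\phi_a\|\leq\|a\|+\ell\|\curl a\|\leq2\ell\|a\|_* .
\end{equation}

By the Cwikel--Lieb--Rozenblum inequality, $-\Delta-U$ has at most $1+C\int U^{3/2}$ negative eigenvalues on $\T$ for $U\geq0$, with $C$ absolute. (This follows from the inequality on $\R^3$ \cite[Theorem XIII.12]{RS} by extending mean-zero functions from the cube.) For $U=|\nabla A|^2+\ell^{-2}|A|^2$, Lemma \ref{lem:field} gives $\int U^{3/2}\lesssim\sum_QA_Q^3\lesssim m$. After $\lesssim m$ further linear conditions on $a$, we therefore have $\int U\phi_a^2\leq\|\nabla\phi_a\|^2$. Since $|A|\leq1$, this implies $\|\phi_aA\|_*\lesssim\|\nabla\phi_a\|$.

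We have found a closed subspace $\mathcal Y$ of codimension $\lesssim m$ on which \eqref{e:high} holds and $\|\mathcal Sa\|_*\leq C_2\ell\|a\|_*$, with $C_2$ absolute. For $a\in\mathcal Y$, write $a=(a-\nabla\phi_a)+\nabla\phi_a$. Then \eqref{e:Tbound} and \eqref{e:parts} give
\[
\|T_{h^{(j)}}a\|\leq C\sqrt{\kappa L}\,\|h^{(j)}\|_\infty\|a\|_*+\|T_{h^{(j+1)}}\mathcal Sa\| .
\]
Let $\mathcal Y_k$ be the set of $a$ with $a,\mathcal Sa,\ldots,\mathcal S^{k-1}a\in\mathcal Y$. It is a closed subspace of codimension $\lesssim km$. For $a\in\mathcal Y_k$, apply the last inequality $k$ times, and bound the final term using \eqref{e:Tbound} and $\|\cdot\|_\eps\leq\ell\|\cdot\|_*$. If $C_0\geq2C_1C_2$, the result is
\[
\|T_ha\|\lesssim\sqrt{\kappa L}\,\Big(\sum_{j<k}2^{-j}+\ell\,2^{-k}\Big)\|a\|_*\lesssim\kappa\sqrt\ell\,\|a\|_* .
\]
Take for $W$ the image under $T_h$ of the orthogonal complement of $\mathcal Y_k$.
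\end{proof}

\subsection{Functions with small support}
A function with small support could lie close to $W$, but only if some elements of $W$ concentrate. A weight removes this possibility.

\begin{lem} \label{lem:weight}
Let $(Z,\mu)$ be a finite measure space, $W\subset L^2(Z)$ a finite-dimensional subspace, and $F>0$. There is a measurable $u\colon Z\to[0,1]$ with $\int(1-u)\,d\mu\leq2F\dim W$ such that
\[
\Big|\int uf\,d\mu\Big|\leq3\,\mu(Z')^{1/2}\dist(f,W)
\]
whenever $f\in L^2(Z)$ vanishes outside a set $Z'$ with $\mu(Z')\leq F$.
\end{lem}
\begin{proof}
Let $v(z)$ be the column vector of values of a basis of $W$. For a positive definite matrix $\Gamma$, put
\[
u_\Gamma=1/\max\{1,\ 2F\,v^t\Gamma^{-1}v\} .
\]
For $\delta>0$, the continuous map $\Gamma\mapsto\delta I+\int u_\Gamma vv^t\,d\mu$ preserves the compact convex set of matrices with $\delta I\preceq \Gamma\preceq\delta I+\int vv^t\,d\mu$. Let $\Gamma$ be a fixed point. Taking a trace gives $\int u_\Gamma\, v^t\Gamma^{-1}v\,d\mu\leq\dim W$. The integrand equals $1/(2F)$ where $u_\Gamma<1$, so $\int(1-u_\Gamma)\,d\mu\leq2F\dim W$. For $w=\xi\cdot v\in W$, we have pointwise
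\[
u_\Gamma w^2\leq u_\Gamma\,(v^t\Gamma^{-1}v)(\xi^t\Gamma\xi)\leq\frac1{2F}\Big(\delta|\xi|^2+\int u_\Gamma w^2\,d\mu\Big).
\]
Let $u$ be a weak* limit point of these weights as $\delta\to0$. Then $\int(1-u)\,d\mu\leq2F\dim W$, and $\int_{Z'}uw^2\,d\mu\leq\frac12\int_Z uw^2\,d\mu$ whenever $w\in W$ and $\mu(Z')\leq F$.

If $f$ vanishes outside $Z'$, it follows that
\[ \|w\|^2_{L^2(u\mu)}\leq2\int_{Z\setminus Z'}uw^2\,d\mu\leq2\|f-w\|^2 . \]
Hence $\|f\|_{L^2(u\mu)}\leq(1+\sqrt2)\|f-w\|$, and the Cauchy--Schwarz inequality completes the proof.
\end{proof}

\subsection{Decomposition of the test field}
\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Apply Lemma \ref{lem:weight} to the space $W$ of Lemma \ref{lem:rank}, with
\[
F=\frac{cV}{\kappa^3\ell m}=\frac{c\Lambda R^2}{\kappa^3\ell} .
\]
For small $c$, \eqref{e:Z} gives $\int u\,d\mu\geq\mu(Z)/2$. Since $T_hA\geq L/2$,
\begin{equation} \label{e:lower}
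\int u\,T_hA\,d\mu\gtrsim V/\kappa .
\end{equation}
We bound the same integral from above by splitting $A$ into pieces that meet few arcs.

For a dyadic cube $Q$ of side $r\leq\Lambda$, let $Z_Q\subset Z$ be the set of arcs that meet $2Q$. Since $|A|\leq1$, every arc has length at least $L\geq r$. An arc in $Z_Q$ thus has length at least $r/2$ inside $3Q$, and \eqref{e:occup} gives $\mu(Z_Q)\leq(2/r)\int_{3Q}|J|$. Consequently,
\begin{equation} \label{e:flux}
\sum_{Q\textrm{ of side }r}\mu(Z_Q)^2\lesssim r\int|J|^2\lesssim rV .
\end{equation}
Call $Q$ \emph{heavy} if $\mu(Z_Q)>F$ and \emph{light} otherwise. There are $\lesssim rV/F^2$ heavy cubes of side $r$, and none for small $r$.

At each scale $r\leq\Lambda$, take a smooth partition of unity $\{\theta_Q\}$ with $\theta_Q\geq0$ supported in $2Q$ and $|\nabla\theta_Q|\lesssim1/r$. Let $\zeta_r$ be the sum of $\theta_Q$ over the heavy cubes of side $r$. For a light cube of side $r$, put
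\[
\vartheta_Q=\theta_Q\prod_{r<r'\leq\Lambda}\zeta_{r'},
\]
where $r'$ is dyadic. The sum of all $\vartheta_Q$ is finite and telescopes to one, and $|\nabla\vartheta_Q|\lesssim1/r$. Let $\mathcal Q_r$ be the set of light cubes of side $r$ with $\vartheta_Q\not\equiv0$. If $r<\Lambda$, each of them lies within distance $Cr$ of a heavy cube of side $2r$, so $\#\mathcal Q_r\lesssim rV/F^2$.

Let $\hat Q$ be the dyadic cube of side $\Lambda$ containing $Q$. Since $r\leq\Lambda\lesssim\ell$, we have $\|\vartheta_QA\|_*\lesssim\sqrt r\,A_{\hat Q}$. The function $T_h(\vartheta_QA)$ vanishes outside $Z_Q$, so Lemmas \ref{lem:rank} and \ref{lem:weight} give
\begin{equation} \label{e:upper}
\int u\,T_hA\,d\mu\lesssim\kappa\sqrt\ell\,\sum_{r\leq\Lambda}\Sigma_r,
\qquad \textrm{where} \quad
\Sigma_r=\sqrt r\sum_{Q\in\mathcal Q_r}\mu(Z_Q)^{1/2}A_{\hat Q} .
\end{equation}

For $r=\Lambda$, we use H\"older's inequality with exponents $4,2,4$. By \eqref{e:flux}, \eqref{e:count}, and $\Lambda\gtrsim R$,
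\[
\Sigma_\Lambda\lesssim\sqrt\Lambda\,(\Lambda V)^{1/4}m^{1/2}(D/\Lambda)^{3/4}\lesssim V\Big(\frac{m\ell}{V}\Big)^{3/4}\lesssim V\Big(\frac{\ell}{R^3}\Big)^{3/4}.
\]
For $r<\Lambda$, we use $\mu(Z_Q)\leq F$ and the bound on $\#\mathcal Q_r$. Combining these either with $A_{\hat Q}\leq1$, or with the Cauchy--Schwarz inequality and $\sum_{Q\in\mathcal Q_r}A_{\hat Q}^2\lesssim m(\Lambda/r)^3$, we obtain
\[
\Sigma_r\lesssim\min\Big\{VF^{-3/2}\,r^{3/2},\ (Vm\Lambda^3/F)^{1/2}\,r^{-1/2}\Big\}.
\]
The sum of $\min\{xr^{3/2},yr^{-1/2}\}$ over dyadic $r$ is $\lesssim x^{1/4}y^{3/4}$. Since $m\Lambda^3=V\Lambda^2/R^2$,
\[
\sum_{r<\Lambda}\Sigma_r\lesssim V^{5/8}(m\Lambda^3)^{3/8}F^{-3/4}=V\Big(\frac{\Lambda}{RF}\Big)^{3/4}\lesssim V\Big(\frac{\kappa^3\ell}{R^3}\Big)^{3/4}.
\]
Comparing \eqref{e:lower} with \eqref{e:upper} now gives $1\lesssim\kappa^{17/4}\ell^{5/4}R^{-9/4}$, which is \eqref{e:goal}. Therefore
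\[
\beta/\alpha=16R^2\lesssim\kappa^{34/9}\ell^{10/9}\lesssim\chi^{5/9}(\log\chi)^4 . \qedhere
\]
\end{proof}

\section{Conclusion and discussion} \label{sec:disc}
We have shown that the widest complete gap of a three-dimensional non-magnetic dielectric of contrast $\chi$ has $\beta/\alpha=\chi^{5/9+o(1)}$. Equivalently, the best ratio of the two edge frequencies is the refractive index contrast raised to the power $5/9+o(1)$. Two isotropic materials, a cubic lattice, and the gap above the second band suffice to attain this exponent.

Several questions remain open. The two bounds differ by a factor $(\log\chi)^6$, and we have not determined the correct logarithmic correction. We have not tracked the constants, and we do not claim that the crystal of Section \ref{sec:lower} is competitive at the contrasts of optical materials. It would be of interest to find the smallest contrast at which a complete gap can exceed that of the quarter-wave stack. Finally, one may ask whether every nearly optimal medium must contain cables and coils in some form, and whether numerical optimization started from coiled networks finds new designs at moderate contrast.

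\appendix
\section{Routing of the strands} \label{sec:routing}
We construct paths with properties (R1)--(R3). Let $p=t^3$, so that $n=p^2$, and translate the block to $[-50p,50p]^3$. The sleeve of the coil contains all points within $\ell^\infty$-distance $25p$ of it.

In the block of a node, join the origin to each site of $[-2p,2p]^3$ by moving first along $x_1$, then along $x_2$, and then along $x_3$. These paths form a tree. Attach each terminal to this cube by the segment perpendicular to its face. The segments are disjoint outside the cube, so the result is still a tree. The path from the origin to a terminal has at most four segments.

In any other block, we must realize a prescribed bijection between the terminals of two faces. Some bijection is realized by parallel segments if the faces are opposite, and by nested L-shaped paths if they are adjacent. It is therefore enough to realize an arbitrary permutation of the $p\times p$ array of wires within distance $10p$ of the first face.

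Every permutation of the array is a product of three permutations, acting within rows, within columns, and within rows. To see this, draw an edge from the initial row to the final row of each wire. This gives a $p$-regular bipartite multigraph, which by K\"onig's theorem is a union of $p$ perfect matchings. Send the wires of the $i$-th matching through column $i$.

It remains to realize a permutation $\pi$ of one row; columns are treated in the same way. Suppose the wires run in the $x_1$ direction, with $x_1$ measured from the start of the stage, and that wire $i$ of row $j$ has $(x_2,x_3)=(2i,2j)$. Wire $i$ advances to $x_1=i+1$ and steps to $x_3=2j+1$. It moves to $x_2=2\pi(i)+1$ and steps back to $x_3=2j$. It then advances to $x_1=p+1$, steps to $x_2=2\pi(i)$, and advances to $x_1=p+2$.

In the plane $x_3=2j+1$, different wires have different values of $x_1$. In the plane $x_3=2j$, each line with odd $x_2$ is used by one wire. Each line with even $x_2$ is used by one wire for $x_1\leq p$ and by one wire for $x_1\geq p+1$. Different rows use different planes. The paths are thus vertex-disjoint, and the three stages together have length $3(p+2)<10p$.

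\end{document}
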